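\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand\themaintheorem{\Alph{maintheorem}}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}

\newcommand{\name}[1]{\textsc{#1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p^{\mathrm{alg}}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fw}{\mathfrak w}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\ev}{ev}

\title[Ultraproducts and the geometric genus]
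{Ultraproducts and a Sharp Bound for the Geometric Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an isolated hypersurface singularity of multiplicity $\nu$ in
$n\geq4$ variables satisfies $\mu-(\nu-1)^n\geq n!\,\bigl(p_g-\binom\nu
n\bigr)$, with equality only for ordinary multiple points, by counting lengths
in an ultraproduct of rings of $p$-th roots. The method also gives K.~Saito's
bound for the spectrum on the whole unit interval, and the strong form of the
spectral genus conjecture.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Dur}, \name{Durfee} asks how large the geometric genus of a surface
singularity can be in terms of its Milnor number. Let $f$ be a function germ on
$(\C^n,0)$ with $f(0)=0$ and with an isolated critical point, and let $\nu\geq2$
be its multiplicity. Recall that the \emph{Milnor number} $\mu$ is the colength
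of the Jacobian ideal $J$ of $f$. The \emph{geometric genus} $p_g$ is the
colength of the ideal of all $h$ for which the residue of $h\,dx/f$ is regular
on a resolution of $f=0$. The expected bound is $n!\,p_g<\mu$ for $n\geq3$; in
this generality it was proposed by \name{K.~Saito} \cite{KSa}. For $n=3$, the
literature covers double points \cite{Tom}, weighted homogeneous germs
\cite{XY}, germs whose link is an integral homology sphere \cite{KoN}, and some
further classes \cite{Eno}. In higher dimensions, \name{Yau} and \name{Zhang}
\cite{YZ} treat weighted homogeneous germs, and \name{Kerner} and
\name{N\'emethi} \cite{KeN} treat non-degenerate germs with a large Newton
diagram.

The model case is an \emph{ordinary} multiple point, meaning that the
projectivized tangent cone is smooth. Then $\mu=(\nu-1)^n$ and
$p_g=\binom\nu n$. \name{Yau} conjectured that these points minimize
$\mu-n!\,p_g$ among the weighted homogeneous germs of multiplicity $\nu$ (see
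\cite{YZ}, and \cite{XY,LY} for $n=3,4$). Our first result shows that no
homogeneity is needed.

\begin{maintheorem}\label{T:A}
Every isolated hypersurface singularity in $n\geq4$ variables satisfies
\[
\mu-(\nu-1)^n\ \geq\ n!\,\Bigl(p_g-\binom\nu n\Bigr).
\]
Equality holds precisely for the ordinary multiple points.
\end{maintheorem}

We pass to characteristic $p$ as in \cite{Sch}. There, \name{Schoutens} attaches to a local
domain $R$ of finite type over $\C$ a sequence of rings $R_p$ of characteristic
$p$, and forms the ultraproduct $\mathcal B(R)$ of their absolute integral
closures. This algebra is flat over $R$ if $R$ is regular, and it detects
rational singularities, that is, in our situation, the vanishing of $p_g$. We
use the rings $R_p$ to measure $p_g$. Let $R$ be the local ring of the ambient
space. Inside $\mathcal B(R)$ lies the ultraproduct of the rings $R_p^{1/p}$,
whose ideals have a real-valued colength. We construct in this ring an ideal
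that behaves like a fractional power $J^\alpha$. It comes from derivatives of
order about $\alpha p$, and so it has no counterpart in $R$ itself. Comparing it
with the multiplier ideals of $f$ gives an inequality (Corollary~\ref{C:main})
which is an equality for all ordinary multiple points.

This inequality also controls the spectrum. Let $N_f(\alpha)$ be the number of
spectral numbers of $f$ that are at most $\alpha$, so that $N_f(1)=p_g$. Let
$\Phi_n(\alpha)$ be the volume of the part of the cube $[0,1]^n$ where
$|u|:=u_1+\dots+u_n\leq\alpha$; for $\alpha\leq1$ it is $\alpha^n/n!$. A number
$0<\alpha<n/2$ is called \emph{dominating} if $N_f(\alpha)<\mu\Phi_n(\alpha)$
for all $f$ in $n$ variables. The problem of finding these values was raised in
\cite{KSa} (see also \cite{AS}), and the generalized Durfee bound for all
$\alpha\leq1$ was conjectured by \name{Kerner} in \cite[\S6]{Ker}.

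\begin{maintheorem}\label{T:B}
Let $n\geq3$. Every $0<\alpha\leq1$ is dominating, and if $g$ is a general
hyperplane section of $f$, then
\[
N_f(\alpha)+\Bigl(\frac{n-1}2-\alpha\Bigr)N_g(\alpha)\ \leq\
\frac{\alpha^n}{n!}\,\mu .
\]
For curves and surfaces, that is, for $n=2$ and $n=3$, the dominating values are
exactly the numbers $0<\alpha\leq(n-1)/2$.
\end{maintheorem}

The \emph{spectral genus} $\tilde p_g$ is the sum of $1-\alpha$ over the
spectral numbers $\alpha<1$. \name{Eriksson} and \name{Freixas i Montplet}
introduce it in \cite{EF} in connection with analytic torsion. They conjecture
the bound below, and verify it for homogeneous germs, for irreducible or weighted
homogeneous curves, and for large Newton diagrams.

\begin{maintheorem}\label{T:C}
For all $n\geq2$, we have $\tilde p_g\leq(\mu-1)/(n+1)!$. Equality holds only
for the ordinary double points and the plane cusp.
\end{maintheorem}

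Several ingredients have known models. That the derivatives of $f^k$ in
characteristic $p$ generate a Frobenius power is shown in \cite{ABL}. Our
estimate for the Cartier operator is the one by which test ideals are compared
with multiplier ideals \cite{HY}, and colengths of such ideals are compared with
multiplicities in \cite{dF}. Theorem~\ref{T:fin} is a logarithmic variant of
\name{Kashiwara}'s direct image argument in \cite{Kas}.

\subsection*{Remark on the range of the results}
We do not know whether Theorem~\ref{T:A} holds for $n=3$, where we only obtain
$6p_g<\mu$. For $n\geq4$, we do not decide whether the values
$1<\alpha\leq(n-1)/2$ are dominating; compare the higher Durfee--Saito
conjectures in \cite{EF2}.

\section{Twisted multiplier ideals}

By finite determinacy, we may take $f$ to be a polynomial. For a field $K$, let
$R_K$ be the localization of $K[x_1,\dots,x_n]$ at the origin, with maximal
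ideal $\fm$, and put $R:=R_\C$. We always assume $n\geq2$. Length is denoted by
$\ell$, and the colength of an ideal $\fq$ by $\lambda(\fq)$.

\subsection{The spectrum}\label{s:spec}
The spectrum of $f$ consists of $\mu$ rational numbers in $(0,n)$. We use the
following facts; for the first two, see \cite{AGV}.
\begin{enumerate}
\item The spectrum is symmetric under $\alpha\mapsto n-\alpha$, and the numbers
$\exp(2\pi i\alpha)$ are the eigenvalues of the monodromy.
\item We have $\mu\geq(\nu-1)^n$, with equality just for ordinary multiple
points. For these, the monodromy has finite order, and the spectral numbers are
the $(k_1+\dots+k_n)/\nu$ with $1\leq k_l<\nu$.
\item If a singularity $f_0$ occurs in arbitrarily small deformations of $f$,
then each interval $(a,a+1]$ contains at least as many spectral numbers of $f$
as of $f_0$ (\cite{Ste}).
\item For $\alpha<1$, the number $N_f(\alpha)$ is the colength of the multiplier
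ideal of $f^\alpha$ (\cite{Bud}), and $N_f(1)=p_g$ (\cite{MSa}).
\end{enumerate}

\subsection{Resolution and coordinates}\label{s:res}
Fix a projective birational map $\pi\colon Z\to\operatorname{Spec}R$ with $Z$
regular, which is an isomorphism away from the origin and factors through the
blow-up of the origin, such that the support $B$ of $\operatorname{div}_Z(f)$
has simple normal crossings. The letter $E$ runs over the exceptional prime
divisors. Put
\[
m_E:=\ord_E\fm,\qquad b_E:=\ord_Ef,\qquad a_E:=1+\ord_E(dx),\qquad
M:=\sum m_EE,
\]
where $dx=dx_1\wedge\dots\wedge dx_n$. Call a linear form $x$
\emph{transversal} if $\ord_Ex=m_E$ for all $E$. We take $x_1,\dots,x_n$ to be
general linear coordinates. By Bertini's Theorem,
$\operatorname{div}_Z(x_l)=M+H_l$, and $B+H_1+\dots+H_n$ has simple normal
crossings. Write $\partial_l:=\partial/\partial x_l$ and
$\theta_l:=x_l\partial_l$.

\begin{lemma}\label{L:trans}
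Let $z$ be a local equation of $M$ at a point $P\in Z$, and put $u_l:=x_l/z$.
Let $\xi_1,\dots,\xi_n$ be elements of the residue field of $P$. If
$\sum\xi_l\,dx_l/z$ vanishes in the fiber of $\Omega^1_Z(\log B)$ at $P$, and
$\xi_lu_l(P)=0$ for all $l\geq2$, then all $\xi_l$ are zero.

In particular, $f,\theta_2f,\dots,\theta_nf$ is a system of parameters of $R$.
\end{lemma}
\begin{proof}
The claim is that a certain map of vector bundles is injective on each fiber.
This is an open condition, so we may assume that $P$ is closed, and hence lies
on some $E$. We have $dx_l/z=du_l+u_l\,dz/z$. Taking the residue along $E$ gives
$\sum\xi_lu_l(P)=0$, so that also $\xi_1u_1(P)=0$. Thus $\xi_l=0$ unless
$P\in H_l$, and $\sum\xi_l\,du_l=0$. The $du_l$ with $P\in H_l$ are independent
in the fiber, by the normal crossings condition. This proves the claim.

At a point $P\neq0$ of the hypersurface, $df=f\cdot df/f$ vanishes in the fiber,
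whereas the gradient of $f$ does not. Hence $\theta_lf(P)\neq0$ for some
$l\geq2$.
\end{proof}

We denote the colength of this system of parameters by $e$.

\subsection{The filtration}\label{s:filt}
Fix $0<\alpha\leq1$. For $h\in R$ and real $t$, put
\[
w(h):=\min_E\frac{\ord_Eh+a_E-\alpha b_E}{m_E},\qquad
\fa_t:=\{w>t\},\qquad \fb_t:=\{w\geq t\},
\]
and let $\Lambda(t):=\lambda(\fa_t)$. The ideal $\fa_0$ is the multiplier ideal
of $f^\alpha$ if $\alpha<1$, and the adjoint ideal if $\alpha=1$
(\cite[\S9.3.E]{Laz}). Hence $\Lambda(0)=N_f(\alpha)$, and $\lambda(\fb_0)$
counts the spectral numbers strictly less than $\alpha$. If $x$ is transversal,
then $w(xh)=w(h)+1$, so that $(\fa_t:x)=\fa_{t-1}$. Therefore
\begin{equation}\label{eq:Delta}
\Delta(t):=\Lambda(t)-\Lambda(t-1)=\lambda(\fa_t+xR).
\end{equation}
In particular, $\Delta$ is non-decreasing.

If $n\geq3$, let $g$ be the restriction of $f$ to the hyperplane $H$ given by
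$x_1=0$. It has multiplicity $\nu$, and we write $\mu'$ for its Milnor number.
The map $H_1\to H$ is a resolution of $g$ as in \S\ref{s:res}. The objects
attached to it get a superscript $g$.

\begin{lemma}\label{L:restr}
For $n\geq3$, we have $\fa_{t+1}|_H\subset\fa^g_t$, whence
$\Delta(t+1)\geq\Lambda^g(t)$. If $\alpha=1$, then $\fb_1|_H=\fb^g_0$, whence
$\Delta(0)\leq\lambda(\fb_0^g)$.
\end{lemma}
\begin{proof}
The exceptional divisors on $H_1$ are the components of the $E\cap H_1$. By
adjunction, their numerical data are $m_E$, $b_E$ and $a_E-m_E$. This gives the
inclusion. Let $\alpha=1$ and $\mathcal L:=\cO_Z(\sum(a_E-b_E)E)$. Local
vanishing for the multiplier ideal of $f^{1-\epsilon}$
(\cite[Theorem 9.4.1]{Laz}) says that $H^1(Z,\mathcal L)=0$. Taking sections in
\[
0\to\mathcal L\xrightarrow{\ x_1\ }\mathcal L(-M)\to\mathcal L(-M)|_{H_1}\to0
\]
shows that $\fb_1$ maps onto $\fb_0^g$. Finally, $\fb_1\subset\fa_0$.
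\end{proof}

\section{Derivatives of $f^s$}

In this section we compare two ideals. The first is generated by logarithmic
derivatives of a power of $f$, and its colength is the same in every
characteristic. The second is generated by ordinary derivatives, and its
colength is governed by $\mu$.

\subsection{Logarithmic derivatives}
Let $K$ be any field, let $\sigma\in K$, and let $f\in R_K$ be such that
$f,\theta_2f,\dots,\theta_nf$ is a system of parameters, of colength $e$. The
operators $\nabla_l:=\theta_l+\sigma\theta_l(f)/f$ on $R_K[1/f]$ commute. They
describe the action of $\theta_l$ on multiples of a symbol $f^\sigma$. Put
\[
F_k:=\sum_{|\gamma|\leq k}R_K\,\nabla_2^{\gamma_2}\cdots\nabla_n^{\gamma_n}(1)
\qquad\text{and}\qquad I_k(\sigma):=f^kF_k\subset R_K .
\]

\begin{proposition}\label{P:flat}
If $\sigma(\sigma-1)\cdots(\sigma-k+1)\neq0$, then $I_k(\sigma)$ has colength
$e\binom{k+n-1}n$.
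\end{proposition}
\begin{proof}
Let $D:=R_K/fR_K$, and let $\fq\subset D$ be the ideal generated by the regular
sequence $\theta_2f,\dots,\theta_nf$. For $1\leq j\leq k$, multiplication by
$f^j$ induces a map $F_j/F_{j-1}\to D$. For $|\gamma|=j$, it sends
$\nabla^\gamma(1)$ to
$\sigma(\sigma-1)\cdots(\sigma-j+1)\prod(\theta_lf)^{\gamma_l}$. So its image is
$\fq^j$.

We claim that this map is injective. Apply $\nabla^\gamma$, with $|\gamma|=j-1$,
to the identities $f\nabla_l(1)=\sigma\theta_lf$ and
$(\theta_if)\nabla_l(1)=(\theta_lf)\nabla_i(1)$. By the Leibniz rule, both
\[
f\,\nabla^\gamma\nabla_l(1)\qquad\text{and}\qquad
(\theta_if)\nabla^\gamma\nabla_l(1)-(\theta_lf)\nabla^\gamma\nabla_i(1)
\]
lie in $F_{j-1}$. Hence $F_j/F_{j-1}$ is a quotient of
$\operatorname{Sym}^j_D\fq$. The latter equals $\fq^j$, because $\fq$ is
generated by a regular sequence, and the claim follows. Consequently,
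\[
\ell(f^{-j}R_K/F_j)-\ell(f^{1-j}R_K/F_{j-1})=\ell(D/\fq^j)=e\binom{j+n-2}{n-1}.
\]
Now sum over $j$.
\end{proof}

\subsection{Ordinary derivatives}
Return to our polynomial $f$ over $\C$. From now on, $K:=\C(s)$, with $s$ a
variable, and we identify $F_k$, for $\sigma=s$, with the $R_K$-module generated
by the $\theta_2^{\gamma_2}\cdots\theta_n^{\gamma_n}f^s$ with $|\gamma|\leq k$.
Let $\fj(k)\subset R_K$ be the ideal generated by the polynomials
$f^{k-s}\partial^\beta f^s$, for $\beta\in\mathbb N^n$ with $|\beta|=k$.

\begin{theorem}\label{T:fin}
There is a constant $C$ such that $\fm^{k+C}\fj(k)\subset I_k(s)$ for all $k$.
\end{theorem}
\begin{proof}
We will construct $R$-modules $G_k$ that contain $\fm^{k+c}\partial^\beta f^s$
for a fixed $c$, and that are generated by finitely many elements under the
operators $s,\theta_2,\dots,\theta_n$.

Let $\zeta_1,\dots,\zeta_n$ be new variables. Define a complex $\cC_k$ of
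sheaves on $Z$ by
\[
\cC_k^j:=\bigoplus_{i+|\beta|\leq k-n+j}
f\,\Omega^j_Z(\log B)(-|\beta|M)\,s^i\zeta^\beta ,
\]
with differential $\delta:=d+\omega\wedge{}$, where
$\omega:=s\,df/f-\sum\zeta_l\,dx_l$. This is well defined, since $dx_l$ is a
section of $\Omega^1_Z(\log B)(-M)$. On rational $n$-forms, put
\[
\ev(h\,dx\,s^i\zeta^\beta):=s^i\partial^\beta(hf^s)\in\C(x)[s]f^s .
\]
This map kills the image of $\delta$. Passing to the generic point of $Z$, we
therefore get a map $\mathbb H^n(Z,\cC_k)\to\C(x)[s]f^s$ on hypercohomology. Let
$G_k$ be its image. We have $G_{k-1}\subset G_k$, and $G_k=0$ for $k<0$.

The operators $X_l:=x_l-\partial/\partial\zeta_l$ preserve $\cC_k$, commute with
$\delta$ and with each other, and satisfy $\ev\circ X_l=x_l\ev$. If $h$ is a
polynomial with $h(0)\neq0$, then $h(X)$ is the sum of the unit $h$ and a
nilpotent operator commuting with it. Thus the $X_l$ make $\cC_k$ a complex of
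$R$-modules, and $G_k$ is an $R$-module. Likewise, $s$ and $X_l\circ\zeta_l$ are
maps of complexes $\cC_k\to\cC_{k+1}$, and $\ev$ turns them into $s$ and
$\theta_l$.

Let $\mathcal S:=\bigoplus\cO_Z(-|\beta|M)s^i\zeta^\beta$. Locally, this is the
polynomial ring over $\cO_Z$ in $s$ and the $\xi_l:=z\zeta_l$. The complex
$\operatorname{gr}\cC:=\bigoplus_k\cC_k/\cC_{k-1}$ is the Koszul complex of
$\omega$ over $\mathcal S$. On it, $X_l$ acts as $x_l$, and $X_l\circ\zeta_l$
acts as $t_l:=u_l\xi_l$. Its cohomology sheaves are coherent
$\mathcal S$-modules, annihilated by the coefficients of $\omega$. By
Lemma~\ref{L:trans}, these coefficients together with $s,t_2,\dots,t_n$ generate
the degree one part of $\mathcal S$. So the cohomology sheaves are coherent over
$\cO_Z[s,t_2,\dots,t_n]$. Since $\pi$ is proper,
$\mathbb H^n(Z,\operatorname{gr}\cC)$ is a finite $R[s,t_2,\dots,t_n]$-module.
By the long exact sequences, $\bigoplus G_k/G_{k-1}$ is a subquotient of it.
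Hence there are finitely many $v_r\in G_{k_r}$ such that
\begin{equation}\label{eq:gen}
G_k=\sum_r\ \sum_{i+|\gamma|\leq k-k_r}
R\,s^i\theta_2^{\gamma_2}\cdots\theta_n^{\gamma_n}v_r\qquad\text{for all $k$.}
\end{equation}

At a prime $\mathfrak p\neq\fm$, the map $\pi$ is an isomorphism and
$f\,\Omega^n_Z(\log B)$ has stalk $R_{\mathfrak p}\,dx$. The map defining $G_k$
factors through the cohomology of the stalk at $\mathfrak p$, so that
$G_k\subset f^{-k}R_{\mathfrak p}[s]f^s$. As $n\geq2$, it follows that
$G_k\subset f^{-k}R[s]f^s$. By Proposition~\ref{P:flat}, we can now choose $c'$
with $\fm^{c'}v_r\subset F_{k_r}$ for all $r$. The $\theta_l$ preserve
$\fm^{c'}$, and $h\,\theta_lv=\theta_l(hv)-\theta_l(h)v$. So \eqref{eq:gen} and
induction on $|\gamma|$ yield
\begin{equation}\label{eq:GF}
\fm^{c'}G_k\subset F_k\qquad\text{for all $k$.}
\end{equation}

Finally, let $c:=\max b_E$. If $|\beta|\leq k$ and $h\in\fm^{|\beta|+c}$, then
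$h\,dx\,\zeta^\beta$ is a global section of $\cC^n_k$, so that
$\partial^\beta(hf^s)\in G_k$. The identity
\[
h\,\partial^\beta f^s=\sum_{\gamma\leq\beta}(-1)^{|\gamma|}\binom\beta\gamma\,
\partial^{\beta-\gamma}\bigl((\partial^\gamma h)f^s\bigr)
\]
then shows that $\fm^{k+c}\partial^\beta f^s\subset G_k$ for $|\beta|=k$. In
view of \eqref{eq:GF}, we may take $C:=c+c'$.
\end{proof}

Recall that the colength of an ideal can only go up if the coefficients of its
generators are specialized. (Apply semicontinuity of rank modulo $\fm^N$, and
let $N$ grow.)

\begin{proposition}\label{P:jac}
The ideal $\fj(k)$ has colength at most $\mu\binom{k+n-1}n$. If $n\geq3$, then,
uniformly in the non-zero linear form $x$ over $K$,
\[
\lambda(\fj(k)+xR_K)\geq\frac{\mu'}{(n-1)!}\,k^{n-1}-o(k^{n-1}).
\]
\end{proposition}
\begin{proof}
The generators $s^{-k}f^{k-s}\partial^\beta f^s$ are polynomials in $1/s$, and
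for $1/s=0$ they become the generators of $J^k$. Since $J$ is a parameter ideal,
the first assertion follows.

Let $\mu^{(i)}$ be the Milnor number of the restriction of $f$ to a general
$i$-plane, with $\mu^{(0)}=1$. By \cite{Tei}, these are the mixed multiplicities
of $\fm$ and $J$. Thus $\fm J$ has multiplicity $\sum\binom ni\mu^{(i)}$. Since
$f$ is integral over $\fm J$ (\cite[\S7.1]{HS}), this multiplicity is at most
$e$. Put
\[
Q(u):=\frac1{(n-1)!}\sum_{i=0}^{n-1}\binom{n-1}i\mu^{(i)}u^{n-1-i},
\qquad\text{so that}\qquad \int_0^1Q(u)\,du\leq\frac{e-\mu}{n!}.
\]
Given $k$, take general linear forms $x,y$ over $K$; it suffices to treat this
$x$. For $0\leq l\leq k+C$, let $\phi(l)$ be the colength of
$\fm^l\fj(k)+xR_K$. For any ideal $\fq$ of finite colength, we have
$\lambda(\fm\fq)-\lambda(\fq)\leq\lambda(\fm\fq+xR_K)$, because
$\fq\subset(\fm\fq:x)$. Hence Proposition~\ref{P:flat} and Theorem~\ref{T:fin}
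give
\begin{equation}\label{eq:sum}
(e-\mu)\binom{k+n-1}n\leq\lambda(\fm^{k+C}\fj(k))-\lambda(\fj(k))
\leq\sum_{l=1}^{k+C}\phi(l).
\end{equation}
Specialize $x,y,1/s$ to $x_1,x_2,0$. Since $J|_H$ contains the Jacobian ideal of
$g$, the result of \cite{Tei} for $g$ gives
$\phi(l)\leq Q(l/k)k^{n-1}+O(k^{n-2})$. The same specialization gives
\[
\phi(l)-\phi(l-1)\leq\lambda(\fm^l\fj(k)+(x,y)R_K)=O(k^{n-2}).
\]
Suppose that $\phi(0)\leq(Q(0)-\eta)k^{n-1}$ for some $\eta>0$ and infinitely
many $k$. Then there is an $\epsilon>0$ such that
$\phi(l)\leq(Q(l/k)-\eta/2)k^{n-1}$ for these $k$ and all $l\leq\epsilon k$.
This contradicts \eqref{eq:sum} for large $k$. As $Q(0)=\mu'/(n-1)!$, we are
done.
\end{proof}

\section{Fractional powers in the ultraproduct}

\subsection{Approximations}\label{s:approx}
As in \cite{Sch}, fix a non-principal ultrafilter on the set of primes, and an
isomorphism of $\C$ with the ultraproduct of the fields $\Fp$. The words
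\emph{almost all} and the symbol $\lim$ refer to this ultrafilter. Choose a
finitely generated subring $A\subset\C$ over which $f$, $\pi$ and the divisors
$E$ are defined. The isomorphism gives homomorphisms $A\to\Fp$ for almost all
$p$, and the approximations of our data are their base changes along these maps
(\cite[\S4]{Sch}). We write $R_p:=R_{\Fp}$ and $f_p$ for the approximations of
$R$ and $f$.

A non-zero element of $A$ has non-zero image for almost all $p$. So, by generic
smoothness and generic flatness, the following holds for almost all $p$. The
reduction of $Z$ is regular, and the reductions of the $E$ are prime divisors
with the same numbers $m_E$, $b_E$, $a_E$. The $x_l$ are transversal, and
$f_p,\theta_2f_p,\dots,\theta_nf_p$ has colength $e$. Moreover, define $w$,
$\fa_t$ and $\fb_t$ on $R_p$ by the formulae of \S\ref{s:filt}. For
$|t|\leq n+1$, only finitely many ideals occur, and for almost all $p$ they have
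the same colengths as in $R$.

The ultraproduct of the $R_p^{1/p}$ is a subring of $\mathcal B(R)$. Taking
$p$-th powers, we describe an ultraproduct of ideals in it by a sequence of
ideals $\fq_p\subset R_p$, and we assign to it the colength
$\lim\lambda(\fq_p)/p^n$. The extension of an ideal of $R$ corresponds to the
sequence of Frobenius powers of its approximations. It keeps its colength, since
$R_p^{1/p}$ is free of rank $p^n$.

\subsection{Extending the filtration}\label{s:ext}
Every $h\in R_p$ has a unique expansion
\[
h=\sum_\gamma h_{[\gamma]}^p\,x^\gamma,\qquad\gamma\in\{0,\dots,p-1\}^n,
\]
with $h_{[\gamma]}\in R_p$. Put
\[
\tilde w(h):=\min_\gamma\bigl(p\,w(h_{[\gamma]})+|\gamma|\bigr).
\]
Multiplication by $x_l$ raises $\gamma_l$ by one, except when $\gamma_l=p-1$. In
that case it resets $\gamma_l$ to zero and multiplies the coefficient by $x_l$.
The operator $\theta_l$ multiplies each term by $\gamma_l$. Therefore
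\begin{equation}\label{eq:wt}
\tilde w(x_lh)=\tilde w(h)+1\qquad\text{and}\qquad
\tilde w(\theta_lh)\geq\tilde w(h).
\end{equation}
It follows that $\{\tilde w\geq b\}$ is an ideal, namely the sum of all
$\fb_t^{[p]}\fm^l$ with $pt+l\geq b$. This description shows that $\tilde w$
does not change if the $x_l$ are replaced by other transversal linear
coordinates.

The next theorem provides the substitute for $J^\alpha$.

\begin{theorem}\label{T:ideal}
For each $0<\alpha\leq1$, there exist a constant $C_1\geq0$ and, for almost all
$p$, ideals $\fj_p\subset R_p$ with the following properties.
\begin{enumerate}
\item\label{i:col} $\lim\lambda(\fj_p)/p^n\leq\mu\alpha^n/n!$.
\item\label{i:wt} $\tilde w(h)\geq(n-\alpha)p-C_1$ for all $h\in\fj_p$.
\item\label{i:hyp} If $n\geq3$, then for any non-zero linear forms $y_p$,
\[
\lim\lambda(\fj_p+y_pR_p)/p^{n-1}\geq\mu'\alpha^{n-1}/(n-1)!\,.
\]
\end{enumerate}
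\end{theorem}
\begin{proof}
Let $k:=\lceil\alpha p\rceil-1$, so that $k<p$. Extend $A\to\Fp$ to $A[s]$ by
sending $s$ to $k$, and extend it further to a homomorphism $V\to\Fp$ on a
valuation ring $V$ of $K$. The latter is surjective, as $K$ contains all roots
of unity. For an ideal $\fq\subset R_K$ of finite colength, let
$\red(\fq)\subset R_p$ be generated by the image of $\fq\cap V[x]$. The
$V$-module $V[x]/(\fq\cap V[x])$ is finitely generated and torsion free, whence
free. So $\red(\fq)$ has the same colength as $\fq$.

Put $\fj_p:=\red(\fj(k))$. If the linear form $y$ lifts $y_p$, then
$\fj_p+y_pR_p$ lies in $\red(\fj(k)+yR_K)$. Thus \eqref{i:col} and \eqref{i:hyp}
follow from Proposition~\ref{P:jac}.

The ideal $I_k(k)\subset R_p$ is generated by the
$\theta_2^{\gamma_2}\cdots\theta_n^{\gamma_n}f_p^k$ with $|\gamma|\leq k$, and
is contained in $\red(I_k(s))$. Since $k!\neq0$ in $\Fp$, these two ideals have
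the same colength by Proposition~\ref{P:flat}, and so they are equal.
Theorem~\ref{T:fin} now gives
\begin{equation}\label{eq:div}
x_1^{k+C}\,\fj_p\subset I_k(k).
\end{equation}

It remains to estimate $\tilde w(h)$ for $h:=f_p^k$. The Cartier operator
$\kappa$ on rational $n$-forms preserves regular forms on a regular variety, and
$\kappa(z^p\eta)=z\kappa(\eta)$. Hence
\[
1+\ord_E\kappa(\eta)\geq(1+\ord_E\eta)/p .
\]
For $\eta=h\prod x_l^{p-1-\gamma_l}\,dx$, we have
$\kappa(\eta)=h_{[\gamma]}\,dx$, and therefore
\[
p\,(\ord_Eh_{[\gamma]}+a_E)\geq\bigl(n(p-1)-|\gamma|\bigr)m_E+kb_E .
\]
Since $k\geq\alpha p-1$, we get $\tilde w(f_p^k)\geq n(p-1)-\max b_E$. By
\eqref{eq:wt}, this bound holds on all of $I_k(k)$. Now \eqref{i:wt} follows
from \eqref{eq:wt} and \eqref{eq:div}.
\end{proof}

\begin{corollary}\label{C:main}
For all $n\geq2$ and $0<\alpha\leq1$, we have
\[
\int_{[0,1]^n}\Lambda(|u|-\alpha)\,du\ \leq\ \frac{\alpha^n}{n!}\,\mu .
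\]
\end{corollary}
\begin{proof}
By \eqref{i:wt}, the colength of $\fj_p$ is at least
$\sum_\gamma\lambda(\fb_{t(\gamma)})$, where
$t(\gamma):=n-\alpha-(|\gamma|+C_1)/p$. Divided by $p^n$, this sum tends to the
integral of $\Lambda(n-\alpha-|u|)$ over the cube. Replace each $u_l$ by $1-u_l$
and use \eqref{i:col}.
\end{proof}

\section{Dominating values and the spectral genus}

\subsection{Proof of Theorem~\ref{T:B}}
Let $n\geq2$. As $\Lambda$ and $\Delta$ are non-decreasing, we have
\begin{equation}\label{eq:conv}
\Lambda(t)\geq\Lambda(0)+\lfloor t\rfloor\,\Delta(i)
\qquad\text{for all $t$, and $i=0,1$.}
\end{equation}
The fractional part of $|u|-\alpha$ is uniformly distributed on the cube, so
$\lfloor|u|-\alpha\rfloor$ has mean $(n-1)/2-\alpha$. Corollary~\ref{C:main}
therefore gives
\begin{equation}\label{eq:two}
N_f(\alpha)+\Bigl(\frac{n-1}2-\alpha\Bigr)\Delta(1)\leq\frac{\alpha^n}{n!}\,\mu .
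\end{equation}
For $n\geq3$, the displayed inequality of the theorem follows, since
$\Delta(1)\geq N_g(\alpha)$ by Lemma~\ref{L:restr}.

Next we show that $N_f(\alpha)<\mu\alpha^n/n!$ if $\alpha\leq1$ and
$\alpha\leq(n-1)/2$. We may assume $N_f(\alpha)>0$. Then $\Delta(1)\geq1$, and
\eqref{eq:two} suffices unless $\alpha=(n-1)/2$. For $n=2$ and $\alpha=1/2$, the
claim is \name{Tomari}'s inequality $8p_g<\mu$ for the surface double point
$f+z^2$ (\cite{Tom}). Let $n=3$ and $\alpha=1$. The blow-up of the origin shows
that $w^g(1)\leq2-\nu\leq0$, so that $0\leq w^g(x_2^j)<1$ for some $j$. For
$t<2$ close to $2$, Lemma~\ref{L:restr} then gives
\[
\Delta(t)\geq\Lambda^g(t-1)>\lambda(\fb^g_0)\geq\Delta(0).
\]
For these $t$, inequality \eqref{eq:conv} with $i=0$ is strict, and the claim
follows from Corollary~\ref{C:main}.

Finally, let $(n-1)/2<\alpha<n/2$. For an ordinary point of large multiplicity
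$\nu$, inclusion and exclusion gives
\begin{align*}
N_f(\alpha)&=\sum_{0\leq j<\alpha}(-1)^j\binom nj
\binom{\lfloor\nu\alpha\rfloor-j(\nu-1)}n\\
&=\mu\Phi_n(\alpha)+\Bigl(\alpha-\{\nu\alpha\}-\frac{n-1}2\Bigr)
\Phi_n'(\alpha)\,\nu^{n-1}+O(\nu^{n-2}).
\end{align*}
The fractional part $\{\nu\alpha\}$ tends to zero along a suitable sequence of
$\nu$. So $\alpha$ is not dominating.\qed

\subsection{Proof of Theorem~\ref{T:C}}
Note that $\tilde p_g=\int_0^1N_f(\alpha)\,d\alpha$. Suppose first that
$n\geq3$, and let $c$ be the smallest spectral number. If $c\geq1$, then
$\tilde p_g=0$, and equality means $\mu=1$. If $c<1$, then $N_f(\alpha)$ and
$\Delta(1)$ are at least $1$ for $\alpha\geq c$. So \eqref{eq:two} gives
$\mu c^n\geq n!$, and integrating \eqref{eq:two} from $c$ to $1$ gives
\begin{align*}
\frac\mu{(n+1)!}-\tilde p_g&\geq\frac{\mu c^{n+1}}{(n+1)!}+\frac{(1-c)^2}2\\
&\geq\frac c{n+1}+\frac{(1-c)^2}2\geq\frac{2n+1}{2(n+1)^2}>\frac1{(n+1)!}.
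\end{align*}

For $n=2$, we compute directly; the resulting formula is a local form of those
for singular fibers in \cite{Tan}. Equality holds for the node, so assume that
$f$ is not a node. Obtain $Z$ by blowing up singular points of the reduced total
transform, of multiplicities $q_1,\dots,q_m\geq2$, and let $r$ be the number of
branches. Then $B$ has $\epsilon:=m+r-1$ double points. The $i$-th blow-up
lowers the delta invariant of the reduced total transform by
$\binom{q_i}2-q_i$, so Milnor's formula $\mu=2\delta-r+1$ becomes
\[
\mu=\sum(q_i-1)(q_i-2)+r-1 .
\]
Write $F:=\operatorname{div}_Z(f)=\sum_{i=0}^mb_iE_i$, where $E_0$ is the strict
transform, and let $K_\pi$ be the relative canonical divisor. Define $E_0^2$ by
declaring $F\cdot E_0=0$. Then $F$ is orthogonal to all $E_i$, and we have
$B^2=-\sum(q_i-1)^2$ and $B\cdot K_\pi=\sum(q_i-1)$. For $\alpha<1$, local
vanishing and Riemann--Roch give
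\[
N_f(\alpha)=\chi\bigl(\cO_{\lfloor\alpha F\rfloor}(K_\pi)\bigr)
=-\tfrac12\{\alpha F\}\cdot(K_\pi+\{\alpha F\}).
\]
Integrate, using
$\int_0^1\{a\alpha\}\{b\alpha\}\,d\alpha=\frac14+\gcd(a,b)^2/(12ab)$ and
$\sum E_i^2=B^2-2\epsilon$. Let $\rho>0$ be the sum of
$\gcd(b_i,b_j)^2/(b_ib_j)$ over the double points of $B$. We obtain
$12\tilde p_g=-2B^2-3B\cdot K_\pi+\epsilon-\rho$, that is,
\[
2\mu-12\tilde p_g=\sum(q_i-2)+r-1+\rho .
\]
This exceeds $2$ unless $\sum(q_i-2)+r-1\leq1$. In that case $\mu\leq2$, so $f$
is a cusp, for which $\tilde p_g=1/6$.\qed

\section{The sharp bound for the geometric genus}

In this section, $n\geq4$ and $\alpha=1$. Put
\[
d:=n-1\qquad\text{and}\qquad\mu_1:=\mu'-(\nu-1)^d\geq0 .
\]
In Corollary~\ref{C:main}, the part of the cube where $|u|<1$ causes a loss. We
will recover it from Theorem~\ref{T:ideal}\eqref{i:hyp}. The first lemma bounds
the loss.

\begin{lemma}\label{L:one}
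The multiplicity of $1$ in the spectrum of $g$ is at least
$\binom{\nu-1}{d-1}-\mu_1/2$.
\end{lemma}
\begin{proof}
Adding a small multiple of $x_2^\nu+\dots+x_n^\nu$ deforms $g$ to an ordinary
$\nu$-fold point $g_0$, whose spectrum contains $1$ with multiplicity
$\binom{\nu-1}{d-1}$. For $0\leq k\leq d$, let $e_k$ be the multiplicity of $k$
for $g_0$ minus that for $g$. For $0\leq k<d$, let $o_k$ be the number of
spectral numbers in $(k,k+1)$ for $g$ minus that for $g_0$. We have $e_0=e_d=0$
and $e_1=e_{d-1}$, and we must show that $2e_1\leq\mu_1$.

By semicontinuity and symmetry, $o_k\geq\max(e_k,e_{k+1})$. Hence
\[
\mu_1=\sum o_k-\sum e_k\geq\tfrac12\sum|e_k-e_{k+1}| .
\]
This proves the claim if $e_k\leq0$ for some $1<k<d-1$. Otherwise,
$\sum e_k\geq2e_1$, because $d\geq3$, and it suffices to show that
$\sum e_k\leq\mu_1$.

The rational Milnor lattice $V_0$ of $g_0$ embeds in that of $g$ with
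codimension $\mu_1$, compatibly with the intersection forms, and the radical of
each form is the fixed space of the monodromy (\cite{AGV}). By linear algebra,
the radical for $g$ has dimension at least $\dim\operatorname{rad}V_0-\mu_1$.
The dimension of a radical is at most the number of integral spectral numbers,
with equality for $g_0$. So $\sum e_k\leq\mu_1$.
\end{proof}

The next two lemmas are versions of standard facts on general hyperplanes and on
the growth of Hilbert functions; compare \cite{Gre}.

\begin{lemma}\label{L:green}
Let $\fq\subset R_p$ have finite colength. For a general linear form $x$, we
have $\fm^j(\fq:x^j)\subset\fq+xR_p$ for all $j<p$.
\end{lemma}
\begin{proof}
Choose $x$ so that multiplication by $x^j$ on $R_p/\fq$ has the largest possible
rank, for each $0<j<p$. Its kernel then forms a vector bundle near $x$. So for
$h\in(\fq:x^j)$ and any linear form $y$, there is an $h'$ such that
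$(x+\epsilon y)^j(h+\epsilon h')$ vanishes modulo $\fq$ and $\epsilon^2$. This
gives $x^{j-1}(jyh+xh')\in\fq$, whence
$\fm(\fq:x^j)\subset(\fq:x^{j-1})+xR_p$. Now use induction on $j$.
\end{proof}

\begin{lemma}\label{L:mac}
Let $(S,\fn)$ be the localization at the origin of a polynomial ring in $d$
variables over a field. Let $\fc$ and $\fq\subset\fq'$ be ideals of finite
colength with $\fn^j\fq'\subset\fq$. For all $a\geq1$, we have
\[
\ell\Bigl(\frac{\fc\fn^a+\fq'}{\fq'}\Bigr)\geq
\Bigl(\frac a{a+j}\Bigr)^{d-1}\ell\Bigl(\frac{\fc\fn^{a+j}+\fq}{\fq}\Bigr).
\]
\end{lemma}
\begin{proof}
Build $\fc$ from $\fc\cap\fq$ in steps $\mathfrak d\subset\mathfrak d+hS$ with
$\fn h\subset\mathfrak d$. Let $U'$ be the space of forms $P$ of degree $a$ with
$hP\in\mathfrak d\fn^a+\fq'$, and let $U$ be the space of forms $P$ of degree
$a+j$ with $hP\in\mathfrak d\fn^{a+j}+\fq$. In such a step, the two lengths
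increase by the codimensions of $U'$ and $U$, and the multiples of $U'$ of
degree $a+j$ lie in $U$. So it suffices to compare these codimensions.

Passing to initial terms, we have a monomial ideal; let $r_b$ be the number of
monomials of degree $b$ outside it. Give weight $\beta_l$ to the pair formed by
a monomial with exponent $\beta$ and its quotient by the $l$-th variable.
Counting these pairs in two ways gives $(b+1)r_{b+1}\leq(b+d)r_b$. Hence
$r_a\geq r_{a+j}\prod_{i=1}^{d-1}(a+i)/(a+j+i)$, which suffices.
\end{proof}

\subsection{Proof of the inequality in Theorem~\ref{T:A}}\label{s:ineq}
Put $c:=\nu-d$, and let ideal powers with exponent at most zero be the unit
ideal. The blow-up of the origin shows that $\fa_i\subset\fm^{c+i}$. So by
\eqref{eq:Delta}, the numbers
\[
L_i:=\Delta(i)-\binom{\nu+i-1}d\qquad(i\geq0)
\]
are non-negative. By Lemma~\ref{L:restr}, the difference $\Delta(1)-\Delta(0)$
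is at least the multiplicity of $1$ in the spectrum of $g$. Thus
Lemma~\ref{L:one} gives
\begin{equation}\label{eq:L}
L_0\leq L_1+\mu_1/2 .
\end{equation}

Let $\fj_p$ and $C_1$ be as in Theorem~\ref{T:ideal}. By \S\ref{s:ext}, we may
choose new transversal coordinates on each $R_p$ so that Lemma~\ref{L:green}
holds for $\fj_p$ and $x_1$. Put
\[
i(\gamma):=n-2-\Bigl\lfloor\frac{|\gamma|+C_1}p\Bigr\rfloor,\qquad
\fw:=\{h\in R_p: h_{[\gamma]}\in\fa_{i(\gamma)}\text{ for all }\gamma\}.
\]
Then $\fw$ is an ideal, because $\fm\fa_i\subset\fa_{i+1}\subset\fa_i$, and it
contains $\fj_p$ by Theorem~\ref{T:ideal}\eqref{i:wt}.

For $-1\leq i\leq n-2$, let $\varepsilon_i$ be the volume of the part of the
cube where $\lfloor|u|\rfloor=i+1$. By symmetry, this is the limiting proportion
of the $\gamma$ with $i(\gamma)=i$. The $n!\,\varepsilon_i$ are the Eulerian
numbers, and Worpitzky's identity reads
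$\sum\varepsilon_i\binom{\nu+i}n=(\nu-1)^n/n!$. Moreover,
$\varepsilon_{-1}=1/n!$, and $\sum_{i\geq1}\varepsilon_i\geq1/2$ since $n\geq4$.
Expressing the $\Lambda(i)$ by means of $p_g=\Lambda(0)$ and the $L_i$, we get
\begin{align*}
\lim\frac{\lambda(\fw)}{p^n}&=\sum_i\varepsilon_i\Lambda(i)\\
&\geq\frac{(\nu-1)^n}{n!}+p_g-\binom\nu n-\frac{L_0}{n!}+\frac{L_1}2
+\sum_{i\geq2}\varepsilon_iL_i .
\end{align*}
We have to show that $\Gamma:=(\mu-(\nu-1)^n)/n!-p_g+\binom\nu n$ is
non-negative. By Theorem~\ref{T:ideal}\eqref{i:col},
\begin{equation}\label{eq:Gamma}
\Gamma\geq-\frac{L_0}{n!}+\frac{L_1}2+\sum_{i\geq2}\varepsilon_iL_i
+\lim\frac{\ell(\fw/\fj_p)}{p^n}.
\end{equation}
If $c<0$, then $L_0=\Delta(0)\leq\Delta(1)=L_1$, so that $\Gamma\geq0$.
Moreover, $\Gamma=0$ then forces $\Delta(1)=0$, whence $p_g=0$ and
$\mu=(\nu-1)^n$, and so $f$ is ordinary. From now on, assume $c\geq0$.

We estimate $\ell(\fw/\fj_p)$ slice by slice. Let $S:=R_p/x_1R_p$, with maximal
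ideal $\fn$. Let $\fq_j$, $\fw_j$ and $\fc_i$ be the images in $S$ of
$(\fj_p:x_1^j)$, $(\fw:x_1^j)$ and $\fa_i$ respectively. Then
\[
\ell(\fw/\fj_p)=\sum_{j\geq0}\ell(\fw_j/\fq_j)\qquad\text{and}\qquad
\ell(\fn^{c+i}/\fc_i)=L_i\quad(0\leq i\leq n-2).
\]
Let $j<p$. Expanding elements of $S$ as in \S\ref{s:ext}, we see that $\fw_j$
consists of all $h$ with $h_{[\gamma']}\in\fc_{i(j,\gamma')}$ for all
$\gamma'\in\{0,\dots,p-1\}^d$. Define a larger ideal $\fw'_j$ in the same way,
with $\fc_i$ replaced by $\fc'_i:=\fc_i+\fn^{c+\max(i,1)}$. Since
$\fc_i\supset\fc_1$ for $i\leq1$, we have
\begin{equation}\label{eq:loss}
\ell(\fw'_j/\fw_j)\leq\sum_{\gamma'}L_{\max(i(j,\gamma'),1)} .
\end{equation}
Put
\[
\fc:=\fc_0^{[p]}\fn^p+(\fn^{c+1})^{[p]}\qquad\text{and}\qquad
\fs_j:=\fc\,\fn^{(d-2)p-j}.
\]
Because $\fn\fc'_i\subset\fc'_{i+1}$, the ideal $\fw'_j$ contains
$(\fc'_i)^{[p]}\fn^{(d-1-i)p-j}$ for $i=0,1$. Therefore $\fs_j\subset\fw'_j$.

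By Lemma~\ref{L:green}, we have $\fn^j\fq_j\subset\fq_0$. Apply
Lemma~\ref{L:mac} with $a=(d-2)p-j$. Bernoulli's inequality gives
$(1-u/(d-2))^{d-1}\geq(1-u)^2$ for $0\leq u\leq1$, and so
\begin{equation}\label{eq:gain}
\ell(\fw'_j/\fq_j)\geq\ell\bigl((\fs_j+\fq_j)/\fq_j\bigr)
\geq(1-j/p)^2\bigl(\lambda(\fq_0)-\lambda(\fs_0)\bigr).
\end{equation}

To bound $\lambda(\fs_0)$, let $q:=\lfloor|\gamma'|/p\rfloor$. If $q\leq d-2$,
then $\fs_0$ contains $h^px^{\gamma'}$ for all $h\in\fn^{c+d-1-q}$. If $q=d-1$,
which happens with limiting proportion $1/d!$, then it does so for all
$h\in\fc_0$. Worpitzky's identity in $d$ variables yields
$\lim\lambda(\fs_0)/p^d\leq((\nu-1)^d+L_0)/d!$. Together with
Theorem~\ref{T:ideal}\eqref{i:hyp}, this gives
\[
\lim\frac{\lambda(\fq_0)-\lambda(\fs_0)}{p^d}\geq\frac{\mu_1-L_0}{d!}.
\]

Now subtract \eqref{eq:loss} from \eqref{eq:gain}, and sum over $0\leq j<2p/5$.
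With $\tau:=\int_0^{2/5}(1-u)^2\,du=98/375$, we obtain
\[
\lim\frac{\ell(\fw/\fj_p)}{p^n}\geq\tau\,\frac{\mu_1-L_0}{d!}-\frac25L_1
-\sum_{i\geq2}\varepsilon_iL_i .
\]
Inserting this in \eqref{eq:Gamma} and using \eqref{eq:L}, we arrive at
\begin{equation}\label{eq:final}
\Gamma\geq\Bigl(\frac1{10}-\frac{\tau+1/n}{d!}\Bigr)L_1
+\frac{\tau-1/n}{2\,d!}\,\mu_1 .
\end{equation}
Since $1/4<\tau<1/3$ and $n\geq4$, both coefficients are positive. Hence
$\Gamma\geq0$.\qed

\subsection{The case of equality}
For an ordinary point, $\Gamma=0$ by \S\ref{s:spec}. Conversely, let $\Gamma=0$.
By \S\ref{s:ineq}, we may assume $c\geq0$, and then \eqref{eq:final} gives
$\mu_1=0$. So $g$ is ordinary. Therefore, the projectivized tangent cone of $f$
has only finitely many singular points $P$, and none lies on $x_1=0$. Suppose
that there is at least one.

On the blow-up of the origin, use the coordinates $z:=x_1$ and $u_l:=x_l/x_1$
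for $l\geq2$, and write $f=z^\nu\tilde f$. The strict transforms of the partial
derivatives of $f$ generate the ideal
\[
\tilde J:=(\nu\tilde f+z\tilde f_z,\ \tilde f_{u_2},\dots,\tilde f_{u_n}),
\]
whose zeros on the exceptional divisor are the points $P$. By
\cite[Theorem 12.4]{Ful}, we have
$\mu-(\nu-1)^n=\sum_P\ell(\cO_P/\tilde J)$.

Near $P$, the $\tilde f_{u_l}$ define a curve with no branch inside $z=0$. Along
each branch, $d\tilde f=\tilde f_z\,dz$. Hence $z\tilde f_z/\tilde f$ tends to a
positive rational number, and $\nu\tilde f+z\tilde f_z$ has the same order as
$z\tilde f_z$. It follows that $\ell(\cO_P/\tilde J)$ is strictly larger than
the Milnor number $\mu(\tilde f,P)$.

On the other hand, for $h\in\fm^c$ we have
$h\,dx/f=(h/z^c)\,dz\,du/\tilde f$. So $h\in\fa_0$ as soon as $h/z^c$ lies in
the adjoint ideal of $\tilde f$ at every $P$. This shows that
\[
p_g-\binom\nu n=\ell(\fm^c/\fa_0)\leq\sum_Pp_g(\tilde f,P).
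\]
By Theorem~\ref{T:B}, we have $n!\,p_g(\tilde f,P)\leq\mu(\tilde f,P)$, both
sides being zero if $\tilde f$ is smooth at $P$. Altogether, $\Gamma>0$, a
contradiction. So $f$ is ordinary.\qed

\end{document}
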